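\documentclass[a4paper,10pt,twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\di}{div}

\title[Compliance Minimization under Arbitrary Uniform Loads]{On the Scaling of Compliance Minimization with Perimeter Penalization under Arbitrary Uniform Loads}
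\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the design of an elastic body which carries a uniform boundary load and minimizes the sum of its compliance, its volume and $\epsilon$ times its perimeter. The scaling in $\epsilon$ of the excess cost was known for uniaxial loads and for planar shear, by work of Kohn, Wirth and Potthoff. We determine it for \emph{every} uniform load and every isotropic material, on piecewise smooth domains in two and three dimensions. Exactly four laws occur: $\epsilon$, $\epsilon^{4/5}$, $\epsilon^{2/3}$ and $\epsilon^{1/2}$. In the first regime the Hashin--Shtrikman bound is attained by a design of finite perimeter. For the \emph{lower} bounds we adapt the Fourier space argument for higher order laminates from \cite{RT23}, with subspaces in place of lamination directions. For the \emph{upper} bounds we nest graded structures which are generated by an obstacle problem.
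\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic task of structural optimization is to distribute material in a domain so that the resulting body is both light and stiff \cite{KS86,AK93,All02}. In general this problem has no solution, since finer and finer perforations perform better and better. A perimeter penalization restores existence (cf.~\cite{AB93}) and selects a length scale. In this article we consider the singularly perturbed cost
\begin{equation}\label{eq:J}
J_\epsilon(\chi,\sigma):=\int_\Omega \C^{-1}\sigma:\sigma\,dx+\int_\Omega\chi\,dx+\epsilon\|D\chi\|_{TV(\Omega)} .
\end{equation}
Here $\Omega\subset\R^n$, $n\in\{2,3\}$, is a bounded Lipschitz domain, $\chi$ is the characteristic function of the material, $\C$ is its elasticity tensor, and $\sigma$ is a stress field in the material which balances a uniform load $F$ on $\p\Omega$.

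Kohn and Wirth initiated the study of the rate at which $\inf J_\epsilon$ approaches $\inf J_0$. In the plane they found the rate $\epsilon^{2/3}$ for a uniaxial load \cite{KW14} and $\epsilon^{1/2}$ for a shear load \cite{KW16}. In three dimensions, Potthoff and Wirth \cite{PW22} treated the uniaxial load, as the first and simplest case of the full phase diagram. To our knowledge, the scaling has remained open for all other three-dimensional loads, and for planar loads with principal stresses of equal sign.

We settle these cases by means of an idea which R\"uland and Tribuzio \cite{RT23} developed for martensitic microstructures. The energy confines the phase indicator to thin cones in frequency space, nonlinear relations force different cones to be active at different frequencies, and a hierarchy of $m$ such scales costs $\epsilon^{2/(m+2)}$. More precisely, we
\begin{itemize}
\item show that for loads of \emph{hydrostatic type} the rate is $\epsilon$, because the unpenalized problem has a minimizer of finite perimeter;
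\item characterize the loads of \emph{first order}, for which the rate is $\epsilon^{2/3}$;
\item find a surface of \emph{borderline} loads between these two classes, on which the rate is $\epsilon^{4/5}$;
\item prove that all other loads are of \emph{second order}, with rate $\epsilon^{1/2}$. In particular, the rate $\epsilon^{2/5}$ of third order laminates never occurs, although the usual optimal microstructure in three dimensions is a laminate of rank three.
\end{itemize}

\subsection{The model and the four classes of loads}

Let $\Sym$ be the space of symmetric $n\times n$ matrices. The material is isotropic, that is, $\C e=2\mu e+\lambda(\tr e)I$ with $\mu>0$ and $2\mu+n\lambda>0$. For $n=3$ its Poisson ratio is $\nu=\frac{\lambda}{2(\lambda+\mu)}\in(-1,\frac12)$. We write
\[
\langle A,B\rangle:=\C^{-1}A:B,\qquad |A|_*^2:=\langle A,A\rangle .
\]
For $F\in\Sym$ and a bounded open set $U$, let $\A_F(U)$ be the set of pairs $\chi\in L^\infty(U;\{0,1\})$, $\sigma\in L^2_{loc}(\R^n;\Sym)$ with
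\begin{equation}\label{eq:adm}
\di\sigma=0\ \text{ in }\R^n,\qquad \sigma=F\ \text{ in }\R^n\setminus U,\qquad (1-\chi)\sigma=0\ \text{ in }U.
\end{equation}
Thus $\sigma$ has the same traction on $\p U$ as $F$, and the voids carry no stress. Up to normalization, \eqref{eq:J}--\eqref{eq:adm} is the model of \cite{KW14,KW16,PW22}. We define
\begin{equation}\label{eq:rho}
\rho=\rho(F):=\inf\Big\{\sum_j|A_j|_*:\ F=\sum_jA_j,\ A_j\in\Sym,\ \det A_j=0\Big\},
\end{equation}
where the sums are finite. If $\rho=0$ the empty design is optimal for all $\epsilon$, and if $\rho\ge1$ the full one is (Remark \ref{rmk:full}). We therefore \emph{assume throughout that $0<\rho<1$}. Then $\rho$ is the optimal volume fraction and
\[
J_*:=|\Omega|\big(|F|_*^2+2\rho-\rho^2\big)
\]
is the infimum of $J_0$. This form of the Hashin--Shtrikman bound is classical \cite{HS63,AK93,All02}, and it also follows from our estimates. The quantity of interest is the \emph{excess cost}
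\[
E_\epsilon(F):=\inf_{(\chi,\sigma)\in\A_F(\Omega)}J_\epsilon(\chi,\sigma)-J_* .
\]

If $n=3$ and $\det F\ne0$, we label the eigenvalues $s_1,s_2,s_3$ of $F$ so that $s_1s_2>0$ and, if $F$ is definite, so that $|s_3|$ is maximal. We then set
\[
\Theta:=\frac{s_1+s_2}{s_3}.
\]

\begin{defi}\label{defi:classes}
The nonzero loads are divided into four classes according to the two middle columns of the following table.
\end{defi}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
class & $n=2$ & $n=3$ & scaling of $E_\epsilon(F)$\\ \hline
hydrostatic type & $\det F>0$ & $\Theta>1$ & $\epsilon$\\
borderline & --- & $\Theta=1$ & $\epsilon^{4/5}$\\
first order & $\det F=0$ & $\det F=0$ or $2\nu-1\le\Theta<1$ & $\epsilon^{2/3}$\\
second order & $\det F<0$ & $\Theta<2\nu-1$ & $\epsilon^{1/2}$
\end{tabular}
\end{center}

\medskip
The last column is the content of Theorems \ref{thm:hydro}--\ref{thm:second}. In these, the constants $c,C,\epsilon_0>0$ depend only on $\Omega$, $\C$ and $F$.

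\subsection{Loads of hydrostatic type and minimizers of finite perimeter}

In both dimensions, $F$ is of hydrostatic type if and only if $\frac{\tr F}{n-1}I-F$ is definite. For these loads the cost is decided near $\p\Omega$, and we use some regularity of the domain. Let $d:=\dist(\cdot,\R^n\setminus\Omega)$.

\begin{defi}\label{defi:pws}
A bounded Lipschitz domain $\Omega$ is \emph{piecewise smooth} if there are a compact set $\emptyset\ne\Sigma\subset\p\Omega$ and constants $c,C>0$ such that, with $d_\Sigma:=\dist(\cdot,\Sigma)$,
\begin{itemize}
\item $|\{d_\Sigma<t\}|\le Ct^2$ for $0<t<1$,
\item on $\{x\in\Omega:\ d<c\,d_\Sigma\}$ the function $d$ is $C^2$ and $|\nabla^2d|\le C/d_\Sigma$.
\end{itemize}
\end{defi}

Examples are $C^2$ domains (take any boundary point for $\Sigma$), and polygons, boxes and circular cylinders (take the corners or edges).

\begin{thm}[Loads of hydrostatic type]\label{thm:hydro}
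Let $F$ be of hydrostatic type and let $\Omega$ be piecewise smooth.
\begin{itemize}
\item[(i)] There are countably many disjoint compact convex sets $K_p\subset\Omega$ with $\sum_p\Per(K_p)<\infty$ and a bounded stress field $\sigma$ such that, for $\chi=\mathbf 1_{\Omega\setminus\bigcup K_p}$, we have $(\chi,\sigma)\in\A_F(\Omega)$ and $J_0(\chi,\sigma)=J_*$.
\item[(ii)] For every $\epsilon\in(0,\epsilon_0)$,
\[
c\epsilon\le E_\epsilon(F)\le C\epsilon .
\]
\end{itemize}
If $\Omega$ is only Lipschitz, then $c\epsilon\le E_\epsilon(F)\le C\epsilon|\log\epsilon|$ for $\epsilon\in(0,\epsilon_0)$.
\end{thm}

It is well known that $J_*$ is attained for such loads by assemblages of coated spheres or ellipsoids \cite{Has62,GK95}. However, filling a cube with coated spheres requires infinite perimeter \cite{Wes60}. The point of (i) is that the perimeter is finite in a \emph{prescribed} domain. For all other loads $J_*$ is not attained at all (Remark \ref{rmk:nonexistence}).

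\subsection{Loads of first order}

The next class contains the uniaxial loads. In three dimensions it also contains all plane stresses and an open set of triaxial loads.

\begin{thm}[Loads of first order]\label{thm:first}
Let $F$ be of first order and let $\Omega$ be a bounded Lipschitz domain. Then for every $\epsilon\in(0,\epsilon_0)$,
\[
c\epsilon^{\frac23}\le E_\epsilon(F)\le C\epsilon^{\frac23}.
\]
\end{thm}

For instance, a pure shear is cheaper in space than in the plane, since it can be carried by parallel plates.

\subsection{Borderline loads}

In three dimensions the two previous classes meet along the surface $\Theta=1$, which has a scaling law of its own.

\begin{thm}[Borderline loads]\label{thm:border}
Let $n=3$, let $F$ be borderline and let $\Omega$ be a bounded Lipschitz domain. Then for every $\epsilon\in(0,\epsilon_0)$,
\[
c\epsilon^{\frac45}\le E_\epsilon(F)\le C\epsilon^{\frac45}.
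\]
\end{thm}

The exponent $\frac45$ is known from two-well problems whose Fourier multiplier vanishes to fourth order \cite{CC15,CM26}. Its origin here is different. The multiplier vanishes identically, and the rigidity comes only from the constraint $(1-\chi)\sigma=0$.

\subsection{Loads of second order}

The remaining loads require two separate length scales.

\begin{thm}[Loads of second order]\label{thm:second}
Let $F$ be of second order and let $\Omega$ be a bounded Lipschitz domain. Then for every $\epsilon\in(0,\epsilon_0)$,
\[
c\epsilon^{\frac12}\le E_\epsilon(F)\le C\epsilon^{\frac12}.
\]
\end{thm}

A typical example is $F=\diag(s,s,-s)$ with $\nu=0$. The standard optimal laminate uses all three coordinate directions. Two of them span a whole plane of optimal normals, and we replace the two corresponding laminations by a single honeycomb.

\subsection{Structure of the argument}

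A Lagrange multiplier $\xi\in\Sym$ for \eqref{eq:rho} turns $J_0-J_*$ into a multi-well energy for divergence-free fields, with the wells $\{0\}$ and $\{A:\langle\xi,A\rangle=1\}$. Its Fourier multiplier vanishes on at most two mutually orthogonal subspaces $V_+,V_-$. These take the role of the coordinate axes in \cite{RT23}. Apart from the borderline case, the scaling is $\epsilon^{2/(m+2)}$, where $m\in\{0,1,2\}$ is the number of \emph{proper subspaces} in which the design has to oscillate.

The main new difficulty lies in the upper bounds. A honeycomb has to be refined towards the boundary, the stress has to vanish exactly in the voids, and the optimal holes are not explicit. We avoid explicit building blocks altogether. Instead we approximate a convex stress potential from below by tangent planes and solve an obstacle problem. The holes are then convex, so that their perimeter is controlled by the positions of the tangent points.

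\subsection{Relation to the literature}

The closest results are \cite{KW14,KW16,PW22}. For boxes and vanishing Poisson ratio they contain Theorem \ref{thm:first} for uniaxial loads and Theorem \ref{thm:second} for planar shear. They also track the dependence on the magnitude of the load, which we do not.

Scaling laws of this type go back to \cite{KM94}. The frequency localization and its improvement through a nonlinearity are taken from \cite{RT22,RT23}, which in turn build on \cite{KKO13} and on the analysis of planar shear in \cite{KW16}. The nesting of two refining structures follows \cite{KW16,RT23}. For recent work on higher order laminates we refer to \cite{MR25,HMR26}.

Optimal periodic arrays of holes were found by Vigdergauz \cite{Vig94}, see also \cite{GK95}. The idea of generating optimal inclusions by an obstacle problem is due to Liu, James and Leo \cite{LJL07,LJL21}. Obstacle problems are also used, for other questions on composites, in \cite{Bog26}, where a particular convex body with infinitely many convex cavities of finite total interface measure is constructed. What we add is a quantitative, anisotropically graded version of the method, and the boundary layer analysis which is needed in a given domain.

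\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{sec:not} derives the multi-well formulation and relates it to Definition \ref{defi:classes}.
\item Sections \ref{sec:prelow} and \ref{sec:preup} provide the tools for the lower and the upper bounds.
\item Sections \ref{sec:hydro}--\ref{sec:second} contain the proofs of Theorems \ref{thm:hydro}--\ref{thm:second}.
\end{itemize}

\section{Notation and Auxiliary Results}\label{sec:not}

We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. The constant may depend on $\Omega$, $\C$ and $F$, but not on the design or on the parameters $\epsilon,\delta,\gamma$. The perimeter $\Per$ is always taken in $\R^n$, and $\Omega_0:=(0,1)^n$. The Fourier transform is $\hat f(k)=(2\pi)^{-n/2}\int e^{-ik\cdot x}f\,dx$. By isotropy we may assume that $F=\diag(s_1,\dots,s_n)$.

We use two standard facts from \cite[Chapter VI]{Ste70}. First, a bounded open set is a union of non-overlapping dyadic cubes whose sides are comparable to their distance from the boundary. Second, the distance $d_A$ from a closed set $A$ has a regularization $\tilde d_A\in C^\infty(\R^n\setminus A)$ with $\tilde d_A\sim d_A$, $|\nabla\tilde d_A|\lesssim1$ and $|\nabla^2\tilde d_A|\lesssim1/d_A$. The constants depend only on $n$. We also use that the perimeter of convex sets is monotone under inclusion.

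\subsection{Calibrations}

For $k\ne0$ let $\Pi_k$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto $\{A\in\Sym:Ak=0\}$. Set
\[
\kappa:=\frac{\lambda}{\lambda+2\mu}\in(-1,1),\qquad\text{so that}\qquad\frac{1-\kappa}{1+\kappa}=1-2\nu\quad\text{if }n=3.
\]
Given $\xi=\diag(\xi_1,\dots,\xi_n)$, we write
\[
a:=\min_i|\xi_i|,\qquad V_\pm:=\ker(\xi\mp aI).
\]
The spaces $V_\pm$ are spanned by coordinate vectors. They are orthogonal if $a>0$ and equal if $a=0$.

\begin{lem}\label{lem:proj}
Let $|k|=1$ and $m(k):=\max_{k'\neq0}|\Pi_{k'}\xi|_*^2-|\Pi_k\xi|_*^2$. Then $m(k)=0$ for $k\in V_+\cup V_-$, and $m(k)\ge c\dist^2(k,V_+\cup V_-)$ with $c=c(\xi,\C)>0$. If $\xi k=tk$, then
\begin{equation}\label{eq:plate}
\Pi_k\xi=\xi-\kappa tI-(1-\kappa)t\,k\otimes k .
\end{equation}
\end{lem}

\begin{proof}
Let $v\odot k$ be the symmetric part of $v\otimes k$. Since $\langle\C(v\odot k),A\rangle=v\cdot Ak$, we have $\xi=\Pi_k\xi+\C(v\odot k)$, where $v$ solves $\mu v+(\lambda+\mu)(v\cdot k)k=\xi k$. This gives \eqref{eq:plate}, and
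\[
|\xi|_*^2-|\Pi_k\xi|_*^2=v\cdot\xi k=\frac{|\xi k|^2}{\lambda+2\mu}+\Big(\frac1\mu-\frac1{\lambda+2\mu}\Big)\min_{t\in\R}|\xi k-tk|^2 .
\]
Both coefficients are positive, as $\lambda+\mu>0$, and both terms are minimal on $V_+\cup V_-$. Let $k_\pm$ and $k_0$ be the projections of $k$ onto $V_\pm$ and $(V_++V_-)^\perp$. Then $|\xi k|^2-a^2\ge c|k_0|^2$, which suffices if $a=0$. If $a>0$, we use in addition that
\[
|\xi k-tk|^2\ge(a-t)^2|k_+|^2+(a+t)^2|k_-|^2\ge a^2\min\{|k_+|^2,|k_-|^2\}
\]
and that $\dist^2(k,V_+\cup V_-)=|k_0|^2+\min\{|k_+|^2,|k_-|^2\}$.
\end{proof}

\begin{defi}
A \emph{calibration} of $F$ consists of a diagonal matrix $\xi$ with $\max_k|\Pi_k\xi|_*=1$ and of weights $q_i\ge0$ such that
\[
F=\sum_{i=1}^nq_i\Pi_{e_i}\xi,\qquad q_i=0\ \text{ unless }e_i\in V_+\cup V_- .
\]
It is \emph{simple} if one of the spaces $V_\pm$ contains all $e_i$ with $q_i>0$.
\end{defi}

The normalization of $\xi$ can always be achieved by passing to $(c\xi,q/c)$ with $c>0$. A calibration satisfies $\langle\xi,A\rangle\le|A|_*$ whenever $\det A=0$, with equality for $A=q_i\Pi_{e_i}\xi$. Hence
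\begin{equation}\label{eq:rhoq}
\rho(F)=\langle\xi,F\rangle=\sum_iq_i .
\end{equation}

\begin{lem}[Calibrations of the four classes]\label{lem:classes}\leavevmode
\begin{itemize}
\item[(i)] A load of hydrostatic type has a calibration with $\xi=tI$ and all $q_i>0$.
\item[(ii)] A borderline load has a calibration with $\xi=tI$, $q_1,q_2>0$ and $q_3=0$.
\item[(iii)] A load of first order has a simple calibration with $V_\pm\ne\R^n$.
\item[(iv)] A load of second order has a calibration with $a>0$ and $\theta_\pm:=\sum_{e_i\in V_\pm}q_i>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi=tI$, $b:=(1-\kappa)t$ and $Q:=\diag(q_i)$. By \eqref{eq:plate}, the relation $F=\sum q_i\Pi_{e_i}\xi$ reads $F=b((\tr Q)I-Q)$, or equivalently
\begin{equation}\label{eq:bQ}
bQ=\frac{\tr F}{n-1}I-F .
\end{equation}
This proves (i). It also proves (ii), where the right-hand side is $\diag(s_2,s_1,0)$.

For (iii), if $s_i=0$ we take $\xi=F/|F|_*$ and the single weight $q_i=|F|_*$. Now let $n=3$, $s_1s_2>0$ and $S:=s_1+s_2$. Before normalization, we take
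\begin{equation}\label{eq:honey}
\xi=\diag(t,t,t'),\qquad t=\frac S{1-\kappa},\qquad t'=s_3+\kappa t,\qquad q=\Big(\frac{s_2}S,\frac{s_1}S,0\Big).
\end{equation}
Then $\Pi_{e_1}\xi=\diag(0,S,s_3)$ and $\Pi_{e_2}\xi=\diag(S,0,s_3)$, so $F=\sum q_i\Pi_{e_i}\xi$. Moreover,
\[
t'^2-t^2=(s_3-S)\Big(s_3+\frac S{1-2\nu}\Big).
\]
Thus \eqref{eq:honey} yields a calibration, necessarily simple, if and only if $s_3\neq0$ and $2\nu-1\le S/s_3\le1$. Since $t'=t$ only if $s_3=S$, (iii) follows.

For (iv), maximize $\langle F,\xi\rangle$ over the compact convex set of diagonal $\xi$ with $|\Pi_{e_i}\xi|_*^2\le1$ for all $i$. The matrices $\Pi_{e_i}\xi$ are diagonal, so the Lagrange multiplier rule and Lemma \ref{lem:proj} provide a calibration. Suppose that it is simple. If one weight is positive, then $\det F=0$. If all $n$ are, then $\xi=tI$ and $F$ is of hydrostatic type by \eqref{eq:bQ}. If $n=3$ and exactly two are, we relabel and rescale so that $q_1+q_2=1$, $q_3=0$ and $\xi=\diag(t,t,t')$. Then either $t=0$ and $\det F=0$, or \eqref{eq:honey} holds and $2\nu-1\le\Theta\le1$. In no case is $F$ of second order. So the calibration is not simple, which is the claim.
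\end{proof}

From now on $(\xi,q)$ denotes a calibration as in Lemma \ref{lem:classes}.

\subsection{The excess as a multi-well energy}

For $(\chi,\sigma)\in\A_F(U)$ we set
\[
\E=\E(\chi,\sigma):=\int_U\big(|\sigma|_*^2+\chi\big)dx-|U|\big(|F|_*^2+2\rho-\rho^2\big),\qquad \tau:=\sigma-F,\qquad f:=(\chi-\rho)\mathbf 1_U .
\]
We further define the quadratic form $H(A):=|A|_*^2-\langle\xi,A\rangle^2$, which is nonnegative on singular matrices. The function $m(k)=1-|\Pi_k\xi|_*^2$ is extended zero-homogeneously. The next lemma is the Hashin--Shtrikman principle with its remainder.

\begin{lem}\label{lem:identity}
For every compactly supported, divergence-free $\tau\in L^2(\R^n;\Sym)$ we have $\int\tau=0$ and $\int H(\tau)\ge0$. For $(\chi,\sigma)\in\A_F(U)$,
\begin{align}
\E&=\int_U\big(\chi-\langle\xi,\sigma\rangle\big)^2dx+\int_UH(\tau)\,dx\label{eq:real}\\
&=\int_{\R^n}|\hat\tau-\hat f\,\Pi_k\xi|_*^2+m(k)|\hat f|^2\,dk.\label{eq:fourier}
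\end{align}
\end{lem}

\begin{proof}
Testing $\di\tau=0$ with linear functions gives $\int\tau=0$. Since $\hat\tau(k)k=0$, we have $\langle\xi,\hat\tau\rangle=\langle\Pi_k\xi,\hat\tau\rangle$, and $\int H(\tau)\ge0$ by Plancherel's theorem. From $\chi\sigma=\sigma$ and $\chi^2=\chi$ we get
\[
|\sigma|_*^2+\chi=(\chi-\langle\xi,\sigma\rangle)^2+H(\sigma)+2\langle\xi,\sigma\rangle\quad\text{in }U .
\]
Integrating and using $\int\tau=0$ and \eqref{eq:rhoq} yields \eqref{eq:real}. As $\chi-\langle\xi,\sigma\rangle=f-\langle\xi,\tau\rangle$ in $U$, this equals $\int f^2-2f\langle\xi,\tau\rangle+|\tau|_*^2\,dx$. Passing to Fourier space and completing the square gives \eqref{eq:fourier}.
\end{proof}

In particular, \eqref{eq:real} and the Cauchy--Schwarz inequality control the volume:
\begin{equation}\label{eq:volume}
\Big|\int_U(\chi-\rho)\,dx\Big|^2\le|U|\,\E .
\end{equation}

\begin{rmk}\label{rmk:full}
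So far we have not used that $\rho<1$. If $\rho\ge1$, then \eqref{eq:volume} gives $\E\ge|U|(\rho-1)^2$, with equality for $\chi=1$, $\sigma=F$.
\end{rmk}

\subsection{Reduction of the upper bounds to the cube}

For the constructions it is convenient to charge the whole boundary of the voids. We set
\[
e_\epsilon(F,U):=\inf_{(\chi,\sigma)\in\A_F(U)}\Big(\E(\chi,\sigma)+\epsilon\Per(\{x\in U:\chi=0\})\Big),
\]
so that $E_\epsilon(F)\le e_\epsilon(F,\Omega)$.

\begin{lem}\label{lem:fill}
Let $\alpha\in(0,1]$ and assume that $e_\epsilon(F,\Omega_0)\lesssim\epsilon^\alpha$ for small $\epsilon$. Let $U$ be bounded and open with $|\{x\in U:\dist(x,\p U)<t\}|\le\Lambda t$ for all $t>0$. Then, with constants independent of $U$,
\begin{equation}\label{eq:fill}
e_\epsilon(F,U)\lesssim\int_U\min\Big\{1,\frac{\epsilon}{\dist(x,\p U)}\Big\}^\alpha dx .
\end{equation}
If $\alpha<1$, the right-hand side is $\lesssim|U|^{1-\alpha}(\epsilon\Lambda)^\alpha$.
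\end{lem}

\begin{proof}
Decompose $U$ into Whitney cubes. In cubes of side $l\lesssim\epsilon$ we take $\chi=1$ and $\sigma=F$, at the cost $(1-\rho)^2l^n$. In the finitely many other cubes we use rescaled designs from $\Omega_0$, at a cost $\lesssim l^n(\epsilon/l)^\alpha$. The fields $\sigma-F$ add up to a divergence-free field, $\E$ is additive, and the perimeter is subadditive. This gives \eqref{eq:fill}. For $\alpha<1$ and $t>0$ we have $\int_U\dist(x,\p U)^{-\alpha}dx\lesssim|U|t^{-\alpha}+\Lambda t^{1-\alpha}$, and we choose $t=|U|/\Lambda$.
\end{proof}

The lemma applies to every bounded Lipschitz domain. By the coarea formula it also applies to a finite disjoint union of bounded open convex sets $U_j$, with $\Lambda=\sum_j\Per(U_j)$.

\section{Preliminaries for the Lower Bounds}\label{sec:prelow}

In all lower bounds we fix $(\chi,\sigma)\in\A_F(\Omega)$ with $P:=1+\|D\chi\|_{TV(\Omega)}<\infty$. We will prove estimates of the form $\E\gtrsim P^{-j}$. For small $\epsilon$ these suffice, since
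\begin{equation}\label{eq:convert}
\E\gtrsim P^{-j}\quad\Longrightarrow\quad J_\epsilon-J_*=\E+\epsilon P-\epsilon\gtrsim\epsilon^{\frac j{j+1}} .
\end{equation}
The following high and low frequency bounds are the whole-space versions of those in \cite[Section 4]{RT23}, see also \cite{KKO13,KW16}.

\begin{lem}\label{lem:freq}
For $R,s>0$ and every subspace $V\ne\R^n$,
\[
\int_{\{|k|\ge R\}}|\hat f|^2dk\lesssim\frac PR,\qquad\int_{\{\dist(k,V)\le s\}}|\hat f|^2dk\lesssim s .
\]
\end{lem}

\begin{proof}
We have $|f|\le1$ and $\|Df\|_{TV(\R^n)}\lesssim P$. Hence $\int|e^{ik\cdot h}-1|^2|\hat f|^2dk=\|f(\cdot+h)-f\|_{L^2}^2\lesssim|h|P$. Averaging over $|h|\le1/R$ gives the first bound. For the second, let $e\perp V$ be a unit vector. By Plancherel's theorem in $e^\perp$, for every $t\in\R$,
\[
\int_{e^\perp}|\hat f(te+k')|^2dk'\le\int_{e^\perp}\Big(\int_\R|f(ye+x')|\,dy\Big)^2dx'\lesssim1 .
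\]
We integrate this over $|t|\le s$.
\end{proof}

\begin{cor}\label{cor:uncertainty}
Let $W$ be the union of at most two proper subspaces of $\R^n$. Then
\[
I_W:=\int_{\R^n}\frac{\dist^2(k,W)}{|k|^2}|\hat f|^2dk\gtrsim P^{-2}.
\]
\end{cor}

\begin{proof}
We split frequency space into $\{|k|\ge R\}$, $\{\dist(k,W)\le s\}$ and the rest. This gives
\[
\min\{\rho,1-\rho\}^2|\Omega|\le\|f\|_{L^2}^2\le C\frac PR+Cs+\frac{R^2}{s^2}I_W .
\]
Now take for $s$ a small constant and for $R$ a large multiple of $P$.
\end{proof}

By \eqref{eq:fourier} and Lemma \ref{lem:proj} we always have
\begin{equation}\label{eq:cone}
I_{V_+\cup V_-}\lesssim\E .
\end{equation}

\section{Preliminaries for the Upper Bounds}\label{sec:preup}

\subsection{Stress potentials}

Let $V\ne\{0\}$ be one of the spaces $V_\pm$, and let $t$ be the corresponding eigenvalue of $\xi$. We define a linear map $L=L_V:\Sym\to\Sym$ by
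\[
L(k\otimes k):=\sum_{i<j}\big(\xi_i+\xi_j-(1+\kappa)t\big)\,(k_ie_j-k_je_i)\otimes(k_ie_j-k_je_i),\qquad k\in\R^n .
\]
Since $L(k\otimes k)k=0$, the field $L\nabla^2\phi$ is divergence-free for every $\phi$. If $\xi=tI$, then $V=\R^n$ and $LA=b((\tr A)I-A)$ with $b=(1-\kappa)t$.

\begin{lem}\label{lem:potential}
For unit vectors $k\in V$ we have $L(k\otimes k)=\Pi_k\xi$. For $A\in\Sym$ and compactly supported $w\in W^{2,2}(\R^n)$,
\begin{equation}\label{eq:potential}
|\langle\xi,LA\rangle-\tr A|\lesssim\sum_{e_i\notin V}|Ae_i|,\qquad 0\le\int H(L\nabla^2w)\,dx\lesssim\sum_{e_i\notin V}\|\nabla\p_iw\|_{L^2}^2 .
\end{equation}
In particular, both quantities vanish if $V=\R^n$.
\end{lem}

\begin{proof}
Let $k\in V$ with $|k|=1$. The pairs with $e_i,e_j\in V$ contribute $(1-\kappa)t\,(\sum_{e_i\in V}e_i\otimes e_i-k\otimes k)$ to $L(k\otimes k)$. The other pairs contribute $\sum_{e_j\notin V}(\xi_j-\kappa t)e_j\otimes e_j$. The sum is \eqref{eq:plate}. It follows that $\langle\xi,L(k\otimes k)\rangle=1$. So $\langle\xi,LA\rangle=\tr A$ whenever the range of $A$ lies in $V$, which gives the first estimate.

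The homogeneous quartic polynomial $H(L(k\otimes k))$ is nonnegative and vanishes on $V$. By Taylor's formula it is $\lesssim|k|^2\dist^2(k,V)$. Plancherel's theorem yields the second estimate.
\end{proof}

In view of \eqref{eq:real}, we look for potentials which are affine in the voids, have Laplacian one in the material, and vary slowly in the directions orthogonal to $V$.

\subsection{Convex holes from an obstacle problem}

The following lemma is a variant of the construction in \cite{LJL07,LJL21}. Convexity is obtained by the usual translation argument for obstacle problems.

\begin{lem}\label{lem:obstacle}
Let $\psi:\R^n\to\R$ have a Lipschitz gradient, with $\nabla^2\psi\ge cI$ for some $c>0$ and $\Delta\psi\le1$ a.e. Let $\emptyset\ne X\subset\R^n$ be closed, and let $T_p(x):=\psi(p)+\nabla\psi(p)\cdot(x-p)$. Then there is a convex function $\phi$ with $0\le\nabla^2\phi\le I$, $\phi\le\psi$ and $\phi=\psi$ on $X$, such that the sets $K_p:=\{\phi=T_p\}$, $p\in X$, have the following properties.
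\begin{itemize}
\item[(i)] They are closed, convex and pairwise disjoint, $K_p\cap X=\{p\}$, and $\nabla\phi=\nabla\psi(p)$ on $K_p$.
\item[(ii)] If $x\in K_p$, then $\psi(x)-T_p(x)\le\psi(x)-T_{\tilde p}(x)$ for all $\tilde p\in X$.
\item[(iii)] $\Delta\phi=1$ in the open set $\R^n\setminus\bigcup_{p\in X}K_p$.
\end{itemize}
\end{lem}

\begin{proof}
Let $g:=\sup_{p\in X}T_p$. This function is convex, $g\le\psi$, and $g=\psi$ on $X$. The supremum is attained because $\psi(x)-T_p(x)\ge\frac c2|x-p|^2$. Let $\mathcal K$ be the class of continuous functions $w\ge g$ with $\Delta w\le1$ in the sense of distributions, and let $\phi$ be its pointwise infimum. Since $\psi\in\mathcal K$, we have $g\le\phi\le\psi$.

Let $w_1,w_2\in\mathcal K$, $h\in\R^n$ and $\theta\in(0,1)$. As $g$ is convex, $\theta w_1(\cdot+(1-\theta)h)+(1-\theta)w_2(\cdot-\theta h)$ belongs to $\mathcal K$, and so it lies above $\phi$. Taking the infimum over $w_1$ and $w_2$ shows that $\phi$ is convex, hence continuous. The mean value inequality for $w-|x|^2/(2n)$ passes to the infimum, so $\Delta\phi\le1$. Together with convexity this gives $0\le\nabla^2\phi\le I$.

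Suppose that $\phi(x_0)>g(x_0)$. In a small ball around $x_0$, replace $\phi$ by the solution of $\Delta w=1$ with the same boundary values. The result belongs to $\mathcal K$ and lies below $\phi$, so it equals $\phi$. Since $\{\phi=g\}=\bigcup K_p$, this proves (iii).

The set $K_p=\{\phi\le T_p\}$ is closed and convex and contains $p$. On it $\phi-T_p$ is minimal, so $\nabla\phi=\nabla\psi(p)$. As $\nabla\psi$ is injective, (i) follows. Finally $g=T_p$ on $K_p$, which is (ii).
\end{proof}

\subsection{Graded perforations of the cube}

We now produce a substitute for branching. For small $\delta>0$ let
\[
\omega(t):=\max\{\dist(t,\Z),\delta^4\}^{-1/4},\qquad\text{so that}\qquad1\le\omega\le\delta^{-1},\qquad\int_0^1\omega^2dt\lesssim1 .
\]
Fix $a_i\ge0$ with $\sum a_i<1$. We consider potentials $\psi(x)=\sum_i\psi_i(x_i)$ such that, for each $i$,
\begin{equation}\label{eq:weights}
\omega_i:=\psi_i''=a_i+\delta^2\omega\qquad\text{or}\qquad\omega_i:=\psi_i''=a_i>0 .
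\end{equation}
For small $\delta$ we have $\omega_i\ge\delta^2\omega$ and $\Delta\psi\le1$. The holes will be elongated in the directions with $a_i=0$. The weight $\omega$ makes them less elongated near the boundary, which avoids a logarithmic loss in the perimeter. Define
\[
Y_i(x):=\int_0^{x_i}\sqrt{\omega_i}\,dt,\qquad r(x):=\dist\big(Y(x),\R^n\setminus Y(\Omega_0)\big).
\]
The map $Y$ is a $1$-Lipschitz homeomorphism of $\R^n$ which maps axis-parallel boxes to axis-parallel boxes. Hence $r$ is $1$-Lipschitz and, with $d=\dist(\cdot,\R^n\setminus\Omega_0)$,
\begin{equation}\label{eq:r}
d\ge r\ge\delta\int_0^d\sqrt\omega\,dt\ge\delta\,d\,\max\{d,\delta^4\}^{-1/8}.
\end{equation}

\begin{prop}[Graded perforation]\label{prop:graded}
For small $\delta$ there are a closed set $X\supset\R^n\setminus\Omega_0$ and a finite set $\PP\subset X\cap\Omega_0$ such that the function $\phi$ from Lemma \ref{lem:obstacle} and $K:=\bigcup_{p\in\PP}K_p$ satisfy:
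\begin{itemize}
\item[(i)] $K\subset\Omega_0$, and $\Delta\phi=1$ in $\Omega_0\setminus(K\cup N)$ for a set $N$ with $|N|\lesssim\delta^4$.
\item[(ii)] If $p\in\PP$ and $x\in K_p$, then $|Y(x)-Y(p)|\le r(p)/9$.
\item[(iii)] If $p,\tilde p\in\PP$ and $p_i\ne\tilde p_i$, then $|Y_i(p)-Y_i(\tilde p)|\gtrsim\min\{r(p),r(\tilde p)\}$.
\item[(iv)] $\sum_{p\in\PP}\Per(K_p)\lesssim\delta^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Comparison of distances.} We claim that $\fint_I\omega\lesssim\inf_I\omega$ for every interval $I$. This is clear if $|I|\ge1$. Otherwise write $\inf_I\omega=t_0^{-1/4}$. If $|I|\le t_0/2$, then $\omega\le(t_0/2)^{-1/4}$ on $I$. If $|I|>t_0/2$, then $\fint_I\omega\lesssim|I|^{-1/4}\lesssim t_0^{-1/4}$. This proves the claim, and the same estimate follows for $\omega_i$.

Let $I$ be the interval between $p_i$ and $x_i$. Both $\psi_i(x_i)-\psi_i(p_i)-\psi_i'(p_i)(x_i-p_i)$ and $(\int_I\sqrt{\omega_i})^2$ lie between $\frac12|I|^2\inf_I\omega_i$ and $|I|\int_I\omega_i$. Therefore
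\begin{equation}\label{eq:bregman}
\psi(x)-T_p(x)\sim|Y(x)-Y(p)|^2\qquad\text{for all }x,p\in\R^n .
\end{equation}

\emph{Step 2: The tangent points.} For a large constant $M\ge\sqrt n$ let
\[
X:=\{r\le\delta^5\}\cup\bigcup_{j\in\Z}\big\{x:\ Y(x)\in2^{-j}\Z^n,\ r(x)\le M2^{-j}\big\},\qquad\PP:=X\cap\{r>\delta^5\}.
\]
The dyadic lattices are nested. Hence $\PP$ is finite, $X$ is closed, and (iii) holds with the constant $1/M$.

Given $x\in\Omega_0$, choose $j$ with $M2^{-j-2}<r(x)\le M2^{-j-1}$. A point of $2^{-j}\Z^n$ closest to $Y(x)$ belongs to $Y(X)$, so $\dist(Y(x),Y(X))\le2\sqrt n\,r(x)/M$. By Lemma \ref{lem:obstacle}(ii) and \eqref{eq:bregman} we can fix $M$, independently of $\delta$, such that
\[
|Y(x)-Y(p)|\le r(x)/10\qquad\text{whenever }p\in X,\ x\in K_p .
\]
(If $x\notin\Omega_0$, then $x=p$.) In particular $r(x)\le\frac{10}9r(p)$, which gives (ii). For $p\in X\setminus\PP$ it shows that $K_p\cap\Omega_0$ is contained in $N:=\Omega_0\cap\{r\le2\delta^5\}$. By \eqref{eq:r} we have $d\le2\delta^4$ on $N$, and (i) follows.

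\emph{Step 3: The perimeter.} By (ii), for $p\in\PP$ the set $K_p$ lies in the box
\[
\mathcal R_p:=\{x:\ |Y_i(x)-Y_i(p)|\le r(p)/9\text{ for all }i\}.
\]
Its sides have length at least $2r(p)/9$, and $|r-r(p)|\le r(p)/2$ on it. By (iii), the boxes have bounded overlap. Using the convexity of $K_p$ and \eqref{eq:r}, we obtain
\[
\sum_{p\in\PP}\Per(K_p)\le\sum_{p\in\PP}\Per(\mathcal R_p)\lesssim\sum_{p\in\PP}\frac{|\mathcal R_p|}{r(p)}\lesssim\int_{\{r>\delta^5/2\}}\frac{dx}r\lesssim\frac{\delta^4}{\delta^5}+\frac1\delta\int_{\Omega_0}d^{-7/8}dx\lesssim\frac1\delta .\qedhere
\]
\end{proof}

\section{Loads of Hydrostatic Type: Proof of Theorem \ref{thm:hydro}}\label{sec:hydro}

Here $V=\R^n$ and $F=LQ$, where $Q=\diag(q_i)$ is positive definite and $\tr Q=\rho$. Applying Lemma \ref{lem:obstacle} to $\frac12Qx\cdot x$, with tangent points accumulating at $\p\Omega$, already gives designs with $\E=0$. However, the natural bound for their perimeter is of order one in each dyadic layer along $\p\Omega$. To make this summable, we first modify the potential so that the required volume fraction of voids tends to zero at the boundary.

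\subsection{A potential adapted to the boundary}

\begin{lem}\label{lem:boundary}
Let $\Omega$ be piecewise smooth. There is a function $\psi$ satisfying the assumptions of Lemma \ref{lem:obstacle} such that $\psi=\frac12Qx\cdot x$ outside $\Omega$ and
\[
0\le v:=1-\Delta\psi\lesssim d/d_\Sigma\quad\text{in }\Omega .
\]
\end{lem}

\begin{proof}
Let $q_0:=\min_i q_i$. We choose $\beta\in C^\infty([0,\infty))$, vanishing for $s\ge\frac12$, with
\[
\beta(0)=\beta'(0)=0,\qquad\beta''(0)=1,\qquad-q_0/2\le\beta''(s)\le1-s\ \text{ on }[0,1].
\]
To find it, let $\beta''$ be $1-s$ times a narrow cut-off at $s=0$, plus a small function supported in $(\frac14,\frac12)$ which ensures that $\int\beta''=\int s\beta''=0$. For a small $c_0>0$ we set $h:=c_0\tilde d_\Sigma$, $s:=d/h$ and
\[
\psi:=\tfrac12Qx\cdot x+(1-\rho)B,\qquad B:=h^2\beta(d/h)\ \text{ in }\Omega,\qquad B:=0\ \text{ elsewhere}.
\]
By Definition \ref{defi:pws}, $B\in C^2(\Omega)$. As a function of $(d,h)$ it has the derivatives
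\[
B_d=h\beta',\quad B_h=h(2\beta-s\beta'),\quad B_{dd}=\beta'',\quad B_{dh}=\beta'-s\beta'',\quad B_{hh}=2\beta-2s\beta'+s^2\beta''.
\]
Thus $B_d/h$, $B_h/h$, $B_{dh}$ and $B_{hh}$ are $O(s)$. On $\{s\le1\}$, the quantities $|\nabla h|$, $h|\nabla^2h|$ and $h|\nabla^2d|$ are $O(c_0)$. Hence, with constants independent of $c_0$,
\[
\nabla^2B=\beta''(s)\nabla d\otimes\nabla d+O(c_0s),\qquad v=(1-\rho)\big(1-\beta''(s)+O(c_0s)\big)\qquad\text{on }\Omega\cap\{s\le1\}.
\]
For small $c_0$ this gives $\nabla^2\psi\ge\frac{q_0}4I$ and $0\le v\lesssim s$. On $\{s>1\}$ the same bounds hold because $B=0$. Finally $|B|\lesssim d^2$ and $|\nabla B|\lesssim d$, so $\nabla\psi$ is Lipschitz across $\p\Omega$.
\end{proof}

\subsection{The exact minimizer}

\begin{proof}[Proof of Theorem \ref{thm:hydro}(i)]
Let $\psi$ be as in Lemma \ref{lem:boundary}. We will use that $d^{-s}\in L^1(\Omega)$ for $s<1$ and $d_\Sigma^{-s}\in L^1(\Omega)$ for $s<2$. By H\"older's inequality with the exponents $\frac94$ and $\frac95$, this implies
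\begin{equation}\label{eq:integrable}
\int_\Omega d^{-7/5}\frac d{d_\Sigma}\,dx<\infty .
\end{equation}

\emph{Step 1: The design.} Let $l:=c_1d^{11/10}$, with $c_1>0$ small. Let $\PP\subset\Omega$ be a maximal set for which the balls $B(p,l(p))$, $p\in\PP$, are disjoint. It is locally finite in $\Omega$, and $\dist(x,\PP)\le3l(x)$ for $x\in\Omega$. We apply Lemma \ref{lem:obstacle} with $X=\PP\cup(\R^n\setminus\Omega)$.

Since $\psi(x)-T_p(x)\sim|x-p|^2$, there is $C_1\ge3$, independent of $c_1$, such that $|x-p|\le C_1l(x)$ for $p\in X$ and $x\in K_p$. We fix $c_1$ so that $l$ has Lipschitz constant at most $1/(100C_1)$. Then $K_p$ does not meet $\Omega$ if $p\notin\Omega$. For $p\in\PP$ we write
\[
l_p:=l(p),\qquad d_p:=d(p),\qquad v_p:=d_p/d_\Sigma(p)\le1,\qquad B_p:=B(p,4C_1l_p).
\]
We have $K_p\subset B(p,2C_1l_p)$. The balls $B_p\subset\Omega$ cover $\Omega$. On each of them $l$, $d$ and $d_\Sigma$ are comparable to their values at $p$. Consequently they have bounded overlap.

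Let $K:=\bigcup_{p\in\PP}K_p$, $\chi:=\mathbf 1_{\Omega\setminus K}$ and $\sigma:=L\nabla^2\phi$. This pair is admissible and $\sigma$ is bounded. We have $\langle\xi,\sigma\rangle=\Delta\phi=\chi$ a.e.\ in $\Omega$, and $\int H(\tau)=0$ by Lemma \ref{lem:potential}. So $\E=0$ by \eqref{eq:real}. It remains to estimate the perimeter.

\emph{Step 2: Local estimates.} The function $u:=\psi-\phi\ge0$ has a $1$-Lipschitz gradient and vanishes on $X$. It satisfies
\[
\Delta u=\mathbf 1_K-v\quad\text{a.e.\ in }\Omega .
\]
Let $u_p:=l_p^{-2}\fint_{B_p}u\,dx$, and note that $u_p\lesssim1$. We use the mean value formula
\begin{equation}\label{eq:mean}
\fint_{B(x,R)}u\,dy-u(x)=\int_{B(x,R)}\Gamma_R(y-x)\Delta u(y)\,dy .
\end{equation}
Here $\Gamma_R$ is nonnegative and bounded by the Green function of the ball with pole at its centre. For $n\in\{2,3\}$ this gives $\Gamma_R(y)\lesssim R^{2-n}(R/|y|)^{n/3}$, and hence $\int_A\Gamma_R\lesssim R^2(|A|/R^n)^{2/3}$ for $A\subset B(0,R)$.

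We apply \eqref{eq:mean} on $B_p$. Since $u(p)=0$ and $\Delta u\le\mathbf 1_K$, we get
\begin{equation}\label{eq:local1}
l_p^nu_p^{3/2}\lesssim|K\cap B_p| .
\end{equation}
Next, for $x\in K_p$, we apply it on $B(x,2C_1l_p)\subset B_p$. Since $u\ge0$ and $\Delta u\ge-v$, we get $|x-p|^2\lesssim\psi(x)-T_p(x)=u(x)\lesssim l_p^2(u_p+v_p)$. As $K_p$ is convex and $u_p+v_p\lesssim1$, it follows that
\begin{equation}\label{eq:local2}
\Per(K_p)\lesssim(\diam K_p)^{n-1}\lesssim l_p^{n-1}(u_p+v_p)^{1/2}.
\end{equation}

\emph{Step 3: A weighted estimate.} For $t>0$ let
\[
\zeta_t:=(\tilde d+t)^{-7/5},\qquad S_t:=\sum_{p\in\PP}l_p^n\,\zeta_t(p)\,u_p^{3/2}<\infty ,
\]
where $\tilde d$ is the regularization of $d$. We have $|\Delta\zeta_t|\lesssim\zeta_t/d^2$ uniformly in $t$. Since $u\le d^2/2$ and $|\nabla u|\le d$, the field $\zeta_t\nabla u-u\nabla\zeta_t$ is Lipschitz and vanishes on $\p\Omega$. Thus \eqref{eq:local1} and an integration by parts give
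\[
S_t\lesssim\int_K\zeta_t\,dx=\int_\Omega v\,\zeta_t\,dx+\int_\Omega u\,\Delta\zeta_t\,dx .
\]
The first integral on the right is bounded uniformly in $t$ by \eqref{eq:integrable}. For the second we use $(l_p/d_p)^2\sim d_p^{1/5}$ and H\"older's inequality:
\[
\int_\Omega u|\Delta\zeta_t|\,dx\lesssim\sum_{p\in\PP}l_p^n\zeta_t(p)\,u_p\,d_p^{1/5}\lesssim S_t^{2/3}\Big(\int_\Omega d^{-4/5}dx\Big)^{1/3}.
\]
Hence $S_t\lesssim1+S_t^{2/3}$, and $S_t$ is bounded uniformly in $t$. Letting $t\to0$ and using \eqref{eq:integrable} once more, we find
\[
S:=\sum_{p\in\PP}l_p^n\,d_p^{-7/5}(u_p+v_p)^{3/2}<\infty .
\]

\emph{Step 4: Conclusion.} By \eqref{eq:local2} and H\"older's inequality,
\[
\sum_{p\in\PP}\Per(K_p)\lesssim S^{1/3}\Big(\sum_{p\in\PP}l_p^n\,l_p^{-3/2}d_p^{7/10}\Big)^{2/3}\lesssim S^{1/3}\Big(\int_\Omega d^{-19/20}dx\Big)^{2/3}<\infty .\qedhere
\]
\end{proof}

\subsection{The scaling law}

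\begin{proof}[Proof of the remaining assertions of Theorem \ref{thm:hydro}]
The upper bound in (ii) follows from (i). Since the cube is piecewise smooth, (i) also gives $e_\epsilon(F,\Omega_0)\lesssim\epsilon$. Then \eqref{eq:fill} with $\alpha=1$ yields $E_\epsilon(F)\lesssim\epsilon|\log\epsilon|$ on Lipschitz domains.

For the lower bound we may assume that $\E\le\epsilon$. For small $\epsilon$, \eqref{eq:volume} shows that both $\{\chi=0\}$ and $\{\chi=1\}$ have measure $\gtrsim1$. The relative isoperimetric inequality then gives $\|D\chi\|_{TV(\Omega)}\gtrsim1$.
\end{proof}

\section{Loads of First Order: Proof of Theorem \ref{thm:first}}\label{sec:first}

\subsection{Upper bound}

The next proposition performs one step of lamination along a subspace. With Section \ref{sec:second} in mind, we allow the cells to carry a constant stress $F_0$.

\begin{prop}[One lamination step]\label{prop:step}
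Let $V\neq\{0\}$ be one of the spaces $V_\pm$ and let $L=L_V$. Assume that
\[
F=F_0+(1-\rho_0)LQ,\qquad\rho_0:=\langle\xi,F_0\rangle<1,
\]
where $Q=\diag(a_i)\ge0$ has its range in $V$ and $\tr Q<1$. Then for small $\delta$ there are a union $U\subset\Omega_0$ of finitely many disjoint open convex sets $U_j$ and a bounded divergence-free field $\sigma$, with $\sigma=F$ outside $\Omega_0$ and $\sigma=F_0$ in $U$, such that
\[
\sum_j\Per(U_j)\lesssim\frac1\delta,\qquad\int_{\Omega_0\setminus U}\big(1-\langle\xi,\sigma\rangle\big)^2dx+\int_{\Omega_0}H(\sigma-F)\,dx\lesssim\delta^2 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: The construction.} The matrix $Q$ may be singular, so we write the potential as a difference of two strictly convex ones. Let $\psi^{(2)}$ be as in \eqref{eq:weights} with $\omega_i=\delta^2\omega$ for all $i$, and let $\psi^{(1)}:=\frac12Qx\cdot x+\psi^{(2)}$. For $j=1,2$, Proposition \ref{prop:graded} provides $\phi^{(j)}$, $K^{(j)}=\bigcup_pK^{(j)}_p$ and $N^{(j)}$. We set
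\[
\sigma:=F_0+(1-\rho_0)L\nabla^2\big(\phi^{(1)}-\phi^{(2)}\big).
\]
Then $\sigma-F=(1-\rho_0)L\nabla^2w$, where $w:=\phi^{(1)}-\phi^{(2)}-\frac12Qx\cdot x$ vanishes outside $\Omega_0$. Let the $U_j$ be the nonempty interiors of the sets $K_p^{(1)}\cap K^{(2)}_{\tilde p}$. The boundary of such a set lies in $(\p K_p^{(1)}\cap K^{(2)}_{\tilde p})\cup(K_p^{(1)}\cap\p K^{(2)}_{\tilde p})$. Since each of the two families is disjoint, the perimeter bound follows from Proposition \ref{prop:graded}(iv).

\emph{Step 2: The energy.} The function $\phi^{(j)}-\psi^{(j)}$ vanishes outside $\Omega_0$, so $\nabla^2\phi^{(j)}$ and $\nabla^2\psi^{(j)}$ have the same integral over $\Omega_0$. Moreover, $0\le A\le I$ implies $|Ae_i|^2\le A_{ii}$. Therefore
\begin{equation}\label{eq:small}
\int_{\Omega_0}|\nabla^2\phi^{(2)}|^2+\sum_{e_i\notin V}|\nabla\p_i\phi^{(1)}|^2\,dx\le\int_{\Omega_0}\Delta\psi^{(2)}+\sum_{e_i\notin V}\p_{ii}\psi^{(1)}\,dx\lesssim\delta^2 .
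\end{equation}
With \eqref{eq:potential} this gives $\int H(\sigma-F)\lesssim\delta^2$. On $\{\Delta\phi^{(1)}=1\}$, again by \eqref{eq:potential},
\[
|1-\langle\xi,\sigma\rangle|=(1-\rho_0)\big|1-\langle\xi,L\nabla^2(\phi^{(1)}-\phi^{(2)})\rangle\big|\lesssim|\nabla^2\phi^{(2)}|+\sum_{e_i\notin V}|\nabla\p_i\phi^{(1)}| ,
\]
which is controlled by \eqref{eq:small}. Up to a null set, the rest of $\Omega_0\setminus U$ lies in $N^{(1)}\cup(\Omega_0\setminus K^{(2)})$. This set has measure at most $|N^{(1)}|+|N^{(2)}|+\int_{\Omega_0}\Delta\phi^{(2)}\lesssim\delta^2$, and $|\sigma|\lesssim1$.
\end{proof}

\begin{cor}\label{cor:simple}
If $F$ has a simple calibration, then $e_\epsilon(F,\Omega_0)\lesssim\epsilon^{2/3}$ for small $\epsilon$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:potential}, $F=LQ$ with $Q=\diag(q_i)$. We apply Proposition \ref{prop:step} with $F_0=0$ and let $\chi=\mathbf 1_{\Omega_0\setminus U}$. By \eqref{eq:real}, $e_\epsilon(F,\Omega_0)\lesssim\delta^2+\epsilon/\delta$. We choose $\delta=\epsilon^{1/3}$.
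\end{proof}

Together with Lemmas \ref{lem:classes}(iii) and \ref{lem:fill}, this proves the upper bound in Theorem \ref{thm:first}.

\subsection{Lower bound}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:first}]
By Lemma \ref{lem:classes}(iii), the spaces $V_\pm$ are proper. Corollary \ref{cor:uncertainty} and \eqref{eq:cone} give $\E\gtrsim P^{-2}$, and \eqref{eq:convert} applies with $j=2$.
\end{proof}

\section{Borderline Loads: Proof of Theorem \ref{thm:border}}\label{sec:border}

Here $n=3$, $\xi=tI$, $LA=b((\tr A)I-A)$ and $F=LQ$ with $Q=\diag(q_1,q_2,0)$, $q_1,q_2>0$. We write $x=(x',x_3)$ and $I':=\diag(1,1,0)$.

\subsection{Upper bound}

The second potential in Proposition \ref{prop:step} creates thin walls of total volume $\delta^2$, which is now too expensive. We omit it and let the existing material carry the corresponding stress. This costs only $\delta^4$.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:border}]
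We apply Proposition \ref{prop:graded} with $\omega_1=q_1$, $\omega_2=q_2$ and $\omega_3=\delta^2\omega$. Then
\begin{equation}\label{eq:mismatch}
L\nabla^2\psi=F+b\,\delta^2\omega(x_3)I' .
\end{equation}
By Proposition \ref{prop:graded}(ii), for $p\in\PP$ and $x\in K_p$ we have
\begin{equation}\label{eq:size}
|x'-p'|\lesssim r(p),\qquad|r(x)-r(p)|\le r(p)/9 .
\end{equation}

\emph{Step 1: The holes are separated in horizontal slices.} Let $p\ne\tilde p$ be in $\PP$, and let $x\in K_p$, $\tilde x\in K_{\tilde p}$ with $x_3=\tilde x_3$. If $p'=\tilde p'$, then $T_p-T_{\tilde p}$ is a nonconstant affine function of the third variable alone. By Lemma \ref{lem:obstacle}(ii) it is nonnegative at $x$ and nonpositive at $\tilde x$, so $x_3$ is its zero. We discard these finitely many values of $x_3$.

In all other slices $p_i\ne\tilde p_i$ for some $i\in\{1,2\}$. Since $\nabla\phi$ is $1$-Lipschitz, Lemma \ref{lem:obstacle}(i) and Proposition \ref{prop:graded}(iii) give
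\[
|x-\tilde x|\ge|\nabla\psi(p)-\nabla\psi(\tilde p)|\ge\sqrt{q_i}\,|Y_i(p)-Y_i(\tilde p)|\gtrsim\min\{r(p),r(\tilde p)\}.
\]
As $r$ is $1$-Lipschitz, \eqref{eq:size} gives $\max\{r(p),r(\tilde p)\}\lesssim\min\{r(p),r(\tilde p)\}+|x-\tilde x|$. Hence there is a constant $c_2\in(0,\frac12)$ such that
\begin{equation}\label{eq:sep}
|x-\tilde x|\ge c_2\big(r(p)+r(\tilde p)\big).
\end{equation}

\emph{Step 2: A corrector.} In each slice, take the characteristic function of the $\frac{c_2}3r(p)$-neighbourhood of the slice of $K_p$ and mollify it in $x'$ with radius $\frac{c_2}6r(p)$. This defines a measurable function $\zeta_p$ on $\R^3$. In each slice it equals one near $K_p$, and $|\nabla_{x'}^j\zeta_p|\lesssim r(p)^{-j}$ for $j\le2$. By \eqref{eq:r} and \eqref{eq:size} it vanishes outside $\Omega_0$. By \eqref{eq:sep}, the supports of the $\zeta_p$ are disjoint in almost every slice. We set
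\[
z:=\frac12\sum_{p\in\PP}\zeta_p\,|x'-p'|^2,\qquad Z:=\begin{pmatrix}\p_{22}z&-\p_{12}z&0\\-\p_{12}z&\p_{11}z&0\\0&0&0\end{pmatrix}.
\]
Then $|Z|\lesssim1$ by \eqref{eq:size}, $Z=I'$ a.e.\ on $K$, and $Z=0$ outside $\Omega_0$. The field $\omega(x_3)Z$ is divergence-free. No regularity in $x_3$ is needed for this, because the third column of $Z$ vanishes.

\emph{Step 3: Conclusion.} Let $\chi:=\mathbf 1_{\Omega_0\setminus K}$ and, using \eqref{eq:mismatch},
\[
\sigma:=F+L\nabla^2(\phi-\psi)+b\,\delta^2\omega(x_3)Z=L\nabla^2\phi+b\,\delta^2\omega(x_3)(Z-I').
\]
The first expression shows that $\sigma$ is divergence-free and equals $F$ outside $\Omega_0$. The second shows that $\sigma=0$ on $K$. So $(\chi,\sigma)\in\A_F(\Omega_0)$.

The quadratic form $\tau\mapsto\int H(\tau)$ is nonnegative on compactly supported divergence-free fields, and it vanishes at $L\nabla^2(\phi-\psi)$ by Lemma \ref{lem:potential}. Hence
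\[
\int H(\sigma-F)\,dx=\int H(b\,\delta^2\omega Z)\,dx\lesssim\delta^4\int_0^1\omega^2dt\lesssim\delta^4 .
\]
Furthermore, $\chi-\langle\xi,\sigma\rangle=\chi-\Delta\phi+O(\delta^2\omega)$, where $\chi-\Delta\phi$ is bounded and vanishes a.e.\ in $\Omega_0\setminus N$. So $\E\lesssim\delta^4$ by \eqref{eq:real}, and $e_\epsilon(F,\Omega_0)\lesssim\delta^4+\epsilon/\delta$. We choose $\delta=\epsilon^{1/5}$ and apply Lemma \ref{lem:fill}.
\end{proof}

\subsection{Lower bound}

Since $m\equiv0$, the estimate \eqref{eq:cone} carries no information. The constraint in the voids provides a weaker replacement.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:border}]
Let $\Lambda(A):=b^{-1}(\frac12\tr A-A_{33})$, so that $\Lambda(LA)=A_{33}$. Then $\Lambda(F)=0$ and $\Lambda(\Pi_k\xi)=k_3^2/|k|^2$. The function $g:=\Lambda(\sigma)=\Lambda(\tau)$ has integral zero. It vanishes outside the material, and in the material $f=1-\rho$. Therefore $\int gf\,dx=0$.

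On the other hand, \eqref{eq:fourier} gives $\|\hat g-k_3^2|k|^{-2}\hat f\|_{L^2}^2\lesssim\E$. Pairing with $\hat f$, we obtain
\begin{equation}\label{eq:weakcone}
I_{\{k_3=0\}}=\int\frac{k_3^2}{|k|^2}|\hat f|^2dk\lesssim\E^{1/2}.
\end{equation}
Corollary \ref{cor:uncertainty} yields $\E\gtrsim P^{-4}$, and \eqref{eq:convert} applies with $j=4$.
\end{proof}

\begin{rmk}\label{rmk:nonexistence}
The estimates \eqref{eq:cone} and \eqref{eq:weakcone} hold for all measurable $\chi$. If $F$ is not of hydrostatic type and $\E=0$, they force $\hat f=0$ a.e., which is impossible. (For planar periodic microstructures, compare \cite{AA99}.) On piecewise smooth domains we thus have a dichotomy: either $J_0$ has no minimizer, or it has one of finite perimeter.
\end{rmk}

\section{Loads of Second Order: Proof of Theorem \ref{thm:second}}\label{sec:second}

Here $V_+$ and $V_-$ are nontrivial and orthogonal, $\theta_\pm>0$ and $\theta_++\theta_-=\rho$.

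\subsection{Upper bound}

As in \cite{KW16,RT23}, we insert a fine structure into each cell of a coarse one.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:second}]
Let
\[
F_0:=\sum_{e_i\in V_+}q_i\Pi_{e_i}\xi,\qquad Q:=\frac1{1-\theta_+}\sum_{e_i\in V_-}q_i\,e_i\otimes e_i .
\]
The load $F_0$ has a simple calibration with the same matrix $\xi$, and $\rho(F_0)=\langle\xi,F_0\rangle=\theta_+$. Moreover, $F=F_0+(1-\theta_+)L_{V_-}Q$ and $\tr Q=\theta_-/(1-\theta_+)<1$. Let $\sigma^{out}$ and $U$ be given by Proposition \ref{prop:step} with $V=V_-$.

For $(\chi^{in},\sigma^{in})\in\A_{F_0}(U)$ we set $\sigma:=\sigma^{out}+\sigma^{in}-F_0$, and $\chi:=\chi^{in}$ in $U$, $\chi:=1$ in $\Omega_0\setminus U$. Then $(\chi,\sigma)\in\A_F(\Omega_0)$. The field $\sigma^{in}-F_0$ has mean zero and vanishes outside $U$, and $\sigma^{out}$ is constant in $U$. Hence $\int H(\sigma-F)=\int H(\sigma^{out}-F)+\int H(\sigma^{in}-F_0)$. Applying \eqref{eq:real} to both $F$ and $F_0$, we get
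\[
\E(\chi,\sigma)=\int_{\Omega_0\setminus U}\big(1-\langle\xi,\sigma^{out}\rangle\big)^2dx+\int_{\Omega_0}H(\sigma^{out}-F)\,dx+\E(\chi^{in},\sigma^{in}).
\]
We now use Corollary \ref{cor:simple} for $F_0$, and Lemma \ref{lem:fill} on $U$ with $\Lambda\lesssim1/\delta$. This gives
\[
e_\epsilon(F,\Omega_0)\le C\delta^2+e_\epsilon(F_0,U)\lesssim\delta^2+\Big(\frac\epsilon\delta\Big)^{2/3}.
\]
For $\delta=\epsilon^{1/4}$ both terms equal $\epsilon^{1/2}$. A second application of Lemma \ref{lem:fill} transfers the bound to $\Omega$.
\end{proof}

\subsection{Lower bound}

Since $n\le3$, one of the spaces $V_\pm$ is a line. Changing the signs of $F$, $\sigma$ and $\xi$ exchanges $V_+$ and $V_-$, so we may assume that $V_-=\R e_n$. We define
\[
\Lambda_+(A):=-\frac{A_{nn}}{(1+\kappa)a},\qquad\Lambda_-(A):=\langle\xi,A\rangle-\Lambda_+(A),\qquad g_\pm:=\Lambda_\pm(\tau).
\]
By \eqref{eq:plate}, $\Lambda_\pm(\Pi_k\xi)$ equals one for $k\in V_\pm$ and zero for $k\in V_\mp$. In particular $\Lambda_\pm(F)=\theta_\pm$, so that $g_\pm=-\theta_\pm$ in the voids. Since $1-\chi=1-\rho-f$ in $\Omega$ and $g_\pm=0$ outside, we obtain the nonlinear relation
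\begin{equation}\label{eq:cubic}
\int_{\R^n}g_+g_-(1-\rho-f)\,dx=\theta_+\theta_-\,|\{x\in\Omega:\chi=0\}| .
\end{equation}

To see how this will be used, imagine that $f=g_++g_-$, where $g_\pm$ have mean zero and depend only on the variables in $V_\pm$. Then $g_+g_-$, $g_+^2g_-$ and $g_+g_-^2$ would all have mean zero, in conflict with \eqref{eq:cubic}. We quantify this by the observation behind the bootstrap argument of \cite{RT23}: a polynomial of a function with spectrum in one thin truncated cone has only low frequencies along the other cone.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:second}]
By \eqref{eq:convert} it suffices to show that $\E P\gtrsim1$. Assume that $\E P\le\gamma^3$ for some $\gamma\in(0,1)$. We show that $\gamma$ cannot be small. Set
\[
R:=\frac P\gamma,\qquad\eta:=\frac\gamma{\sqrt P},\qquad R':=\eta R,\qquad\text{so that}\qquad\eta R'=\gamma,\quad\frac\E{\eta^2}\le\gamma,\quad\eta\le\gamma .
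\]
We write $k_\pm$ for the projection of $k$ onto $V_\pm$.

\emph{Step 1: Localization to two separated cones.} Let
\[
C_\pm:=\{k:\ \dist(k,V_\pm)\le\eta|k|,\ 6R'\le|k|\le R\}.
\]
A frequency outside $C_+\cup C_-$ satisfies $|k|>R$, or $\dist(k,V_+\cup V_-)>\eta|k|$, or $\dist(k,V_+\cup V_-)\le6\eta R'=6\gamma$. Lemma \ref{lem:freq} and \eqref{eq:cone} therefore give
\begin{equation}\label{eq:loc}
\int_{\R^n\setminus(C_+\cup C_-)}|\hat f|^2dk\lesssim\frac PR+\frac\E{\eta^2}+\gamma\lesssim\gamma .
\end{equation}
Since $V_+\perp V_-$, we also have
\begin{equation}\label{eq:gap}
|k_\mp|\le R'\quad\text{and}\quad|k_\pm|\ge5R'\qquad\text{for }k\in C_\pm .
\end{equation}

\emph{Step 2: Bounded approximations of $g_\pm$.} Let $\vartheta:\R^n\to[0,1]$ be smooth and even, equal to one on $B(0,1)$ and supported in $B(0,2)$. Define real functions $f_\pm$ by
\[
\hat f_\pm(k):=\vartheta(k_\mp/R')\hat f(k).
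\]
Each $f_\pm$ is the convolution of $f$ with a measure on $V_\mp$ whose total variation does not depend on $R'$. Thus $\|f_\pm\|_{L^\infty}+\|f_\pm\|_{L^2}\lesssim1$. By \eqref{eq:gap}, the multiplier equals one on $C_\pm$ and zero on $C_\mp$. So \eqref{eq:loc} gives
\begin{equation}\label{eq:fpm}
\|\hat f_\pm-\mathbf 1_{C_\pm}\hat f\|_{L^2}\lesssim\gamma^{1/2}.
\end{equation}
The function $\Lambda_\pm(\Pi_k\xi)$ is smooth on the unit sphere and zero-homogeneous. On $C_+\cup C_-$ it therefore differs from $\mathbf 1_{C_\pm}$ by $O(\eta)$. By \eqref{eq:fourier}, $\|\hat g_\pm-\Lambda_\pm(\Pi_k\xi)\hat f\|_{L^2}^2\lesssim\E\le\gamma$. Combining these facts with \eqref{eq:loc} and \eqref{eq:fpm}, we obtain
\begin{equation}\label{eq:approx}
\|g_+-f_+\|_{L^2}+\|g_--f_-\|_{L^2}+\|f-f_+-f_-\|_{L^2}\lesssim\gamma^{1/2}.
\end{equation}

\emph{Step 3: The nonlinearity.} The functions $f_+$ and $f_+^2$ are bounded in $L^2$, and their Fourier transforms are supported in $\{|k_-|\le4R'\}$. By \eqref{eq:gap} this set does not meet $C_-$. By \eqref{eq:fpm}, the $L^2$ norm of $\hat f_-$ on it is $\lesssim\gamma^{1/2}$. Plancherel's theorem, and the same argument with the signs exchanged, yield
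\begin{equation}\label{eq:orth}
\Big|\int f_+f_-\,dx\Big|+\Big|\int f_+^2f_-\,dx\Big|+\Big|\int f_+f_-^2\,dx\Big|\lesssim\gamma^{1/2}.
\end{equation}

\emph{Step 4: Conclusion.} In \eqref{eq:cubic} we first replace $g_\pm$ by $f_\pm$, using \eqref{eq:approx} and $|1-\rho-f|\le1$. We then replace $f$ by $f_++f_-$, using \eqref{eq:approx} and $\|f_+f_-\|_{L^2}\lesssim1$. With \eqref{eq:orth} this gives
\[
\theta_+\theta_-\,|\{x\in\Omega:\chi=0\}|=\int f_+f_-(1-\rho-f_+-f_-)\,dx+O(\gamma^{1/2})=O(\gamma^{1/2}).
\]
By \eqref{eq:volume}, the voids have measure at least $(1-\rho)|\Omega|-C\gamma^{3/2}$. Hence $\gamma\gtrsim1$, which completes the proof.
\end{proof}

\end{document}
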